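\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\V{\mathcal V}
\def\C{\mathcal C}
\def\D{\mathcal D}

\begin{document}
\title{Dimension product structure of typical hyperbolic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hasselblatt and Schmeling conjectured that, at least generically, the dimension of a hyperbolic set is the sum of the dimensions of its stable and unstable slices. We prove this for the Hausdorff and box-counting dimensions, with no conformality, bunching or domination assumption. The sum rule holds for every slice, and at every parameter of a generic finite-dimensional family of $C^r$ diffeomorphisms. It also holds in the volume-preserving and symplectic classes. The two summands are the zeros of sub-additive pressure functions. The proof uses a many-point version of the generalized transversality condition of Feng and Simon.
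\end{abstract}

\maketitle

\section{Introduction}
\label{S-1}

This paper concerns the dimension of hyperbolic sets on which the derivative is not conformal along the stable or the unstable bundle.

A locally maximal hyperbolic set is locally homeomorphic to the product of two \emph{slices}, namely its intersections with a stable and an unstable manifold. On surfaces, dimension respects this product. The Hausdorff and box-counting dimensions of the set both equal the sum of the dimensions of the slices, and they vary continuously with the map \cite{MM, Takens, PV}. The sum rule extends to conformal hyperbolic sets \cite{Barreira, Pesin}, and Barreira, Pesin and Schmeling \cite{BPS} proved its analogue for hyperbolic measures. For general hyperbolic sets, the holonomies between slices are only H\"older continuous (see \cite{HW}), so it is not even clear that different slices have the same dimension. Moreover the Hausdorff and box-counting dimensions may differ \cite{PW}, and the former may be discontinuous \cite{BDV}.

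In 2004, Hasselblatt and Schmeling \cite{HS} conjectured that the sum rule holds for all hyperbolic sets, at least generically or under mild hypotheses, for both the Hausdorff and the upper box-counting dimension. They proved it for a class of Smale solenoids. The other non-conformal formulas known to us also concern special models, such as thin solenoids with transversal crossings \cite{Bothe, Simon, MPR, BS} and certain families of horseshoes in $\R^3$ \cite{SS}.

More is known for repellers and iterated function systems (IFSs), where only one direction is present. Falconer \cite{F88, F94} introduced the singularity dimension. After work of Zhang \cite{Zhang} and of Cao, Pesin and Zhao \cite{CPZ}, Feng and Simon \cite{FS1} showed that it bounds the upper box-counting dimension of every $C^1$ repeller. In \cite{FS2} they showed that a generalized transversality condition (GTC) gives equality for almost every member of a family of IFSs. They verified the GTC for translations of dominated triangular systems, conformal systems and their products. Recently Li, Pan, Tong and Xu \cite{LPTX} obtained dimension formulas for non-conformal surface repellers and planar IFSs.

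Here we adapt the GTC to sets of saddle type and prove the generic form of the Hasselblatt--Schmeling conjecture. We need some notation to state the results.

Let $M$ be a closed smooth Riemannian manifold of dimension $d$. A \emph{basic set} of a $C^1$ diffeomorphism $f$ of $M$ is a compact, invariant, transitive, locally maximal hyperbolic set $\Lambda$. Its splitting is $E^s\oplus E^u$, and its continuation for $g$ near $f$ is $\Lambda_g$. For $x\in\Lambda$ and small $\varepsilon>0$, its slices are
$$
\Lambda^s_\varepsilon(x)=\Lambda\cap W^s_\varepsilon(x),\qquad \Lambda^u_\varepsilon(x)=\Lambda\cap W^u_\varepsilon(x).
$$
If $T$ is a linear isomorphism between $p$-dimensional Euclidean spaces, with singular values $\alpha_1(T)\ge\dots\ge\alpha_p(T)$, put
$$
\phi^\sigma(T)=\begin{cases}\alpha_1(T)\cdots\alpha_k(T)\,\alpha_{k+1}(T)^{\sigma-k}&\text{if } k=\lfloor\sigma\rfloor<p,\\ |\det T|^{\sigma/p}&\text{if }\sigma\ge p.\end{cases}
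$$

\begin{de}
Let $\Lambda$ be an infinite basic set of $f$. For $\sigma\ge0$ set
\begin{equation}\label{e-P}
P^s(\sigma)=\sup_\mu\Big\{h_\mu(f)+\lim_{n\to\infty}\frac1n\int\log\phi^\sigma(Df^n|E^s)\,d\mu\Big\},
\end{equation}
where $\mu$ runs over the invariant probability measures on $\Lambda$. This function is continuous and strictly decreasing, with $P^s(0)>0$. The \emph{stable singularity dimension} $d^s(f,\Lambda)$ is its unique zero, and $d^u(f,\Lambda):=d^s(f^{-1},\Lambda)$. For a periodic orbit we set $d^s=d^u=0$.
\end{de}

Our first result holds without any genericity. It is the counterpart of \cite{FS1} for sets of saddle type.

\begin{thm}\label{thm-1}
Let $\Lambda$ be a basic set of a $C^1$ diffeomorphism $f$. Then for all $x\in\Lambda$ and small $\varepsilon>0$,
$$
\overline{\dim}_B\Lambda^s_\varepsilon(x)\le d^s(f,\Lambda),\qquad \overline{\dim}_B\Lambda^u_\varepsilon(x)\le d^u(f,\Lambda),
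$$
and $\overline{\dim}_B\Lambda\le d^s(f,\Lambda)+d^u(f,\Lambda)$.
\end{thm}

Since the holonomies need not be Lipschitz, the last inequality is not a formal consequence of the first two.

Next let $\D$ be one of the following spaces:
\begin{itemize}
\item all $C^r$ diffeomorphisms of $M$, where $1\le r\le\infty$;
\item those preserving a given smooth volume form or symplectic form, where $2\le r\le\infty$.
\end{itemize}
For an integer $b\ge0$, let $\D_b$ be the space of $C^r$ maps $(t,x)\mapsto f_t(x)$ on $[0,1]^b\times M$ with $f_t\in\D$ for all $t$. With the $C^r$ topology it is a Baire space, and $\D_0=\D$. Our main result is the following.

\begin{thm}\label{thm-2}
For each $b\ge0$ there is a residual set of families $(f_t)\in\D_b$ such that the following statements hold for every $t\in[0,1]^b$ and every basic set $\Lambda$ of $f_t$.
\begin{itemize}
\item[(i)] For every $x\in\Lambda$ and small $\varepsilon>0$,
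\begin{align*}
\dim_H\Lambda^s_\varepsilon(x)&=\dim_B\Lambda^s_\varepsilon(x)=d^s(f_t,\Lambda),\\
\dim_H\Lambda^u_\varepsilon(x)&=\dim_B\Lambda^u_\varepsilon(x)=d^u(f_t,\Lambda).
\end{align*}
\item[(ii)] $\dim_H\Lambda=\dim_B\Lambda=d^s(f_t,\Lambda)+d^u(f_t,\Lambda)$.
\item[(iii)] The function $g\mapsto\dim_H\Lambda_g$ is continuous at $f_t$ in the $C^1$ topology.
\end{itemize}
\end{thm}

The case $b=0$ is the generic form of the conjecture. Since $b$ is arbitrary, the exceptions have infinite codimension, in the sense that generic families avoid them altogether. This applies in particular to the phenomena found in \cite{PW, BDV}. For a hyperbolic attractor the theorem gives the dimension $\dim E^u+d^s$, with no thinness assumption.

Some genericity is needed. Multiply a linear two-branch planar horseshoe of stable ratio $\lambda$ by a contraction of the line of ratio $\lambda'\in(\lambda,1/2)$. The stable slices then have dimension $\log2/|\log\lambda|$, whereas $d^s=\log2/|\log\lambda'|$.

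The idea we take from \cite{FS2} is that a transversality estimate, expressed through the singular value function, may lose a factor of small exponential rate without harming the dimension. We spend this allowance on giving each long return branch its own, exponentially small, translation. This yields an estimate of GTC type for arbitrary derivatives (Lemma \ref{lem-gtc}). The estimate is conditional on all the other translations, so it can be multiplied over many orbits. The resulting bound holds on all stable leaves and for all parameters at once, and it survives $C^1$ perturbations. Uniformity over the leaves then takes the place of Lipschitz holonomy.

Several other ingredients have earlier sources. Independent translations appear in \cite{MY, JPS}, and higher moments for random self-affine sets appear in \cite{F10}. Our finite counting condition is in the spirit of Tsujii's \cite{Tsujii, AGT}. The return branches are those of Katok \cite{Katok}, and the passage from slices to the whole set is Marstrand's argument \cite{Marstrand}.

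Section \ref{S-2} collects background and a covering lemma, from which Theorem \ref{thm-1} is deduced in Section \ref{S-3}. Section \ref{S-4} reduces the lower bounds to a counting condition. Section \ref{S-5} obtains that condition by transversality, and Section \ref{S-6} completes the proof of Theorem \ref{thm-2}.

\section{Preliminaries}
\label{S-2}

We use the standard theory of hyperbolic sets as presented in \cite{KH}. For an open set $U\subset M$, let $\mathcal H_U$ be the set of $C^1$ diffeomorphisms $g$ such that $\Lambda_g=\bigcap_{n\in\mathbb Z}g^n(\overline U)$ is a basic set contained in $U$. The set $\mathcal H_U$ is $C^1$-open.

\subsection{Sub-additive pressure and dominated horseshoes}

\begin{lem}\label{lem-P}
Let $\Lambda$ be an infinite basic set of $f$.
\begin{itemize}
\item[(i)] The supremum in \eqref{e-P} is attained at an ergodic measure. Moreover $d^s(f,\Lambda)\le\dim E^s$.
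\item[(ii)] $P^s(\sigma)=\lim_{N\to\infty}\frac1N P\big(f^N|\Lambda,\ \log\phi^\sigma(Df^N|E^s)\big)$, where $P$ is the classical topological pressure.
\item[(iii)] The function $g\mapsto d^s(g,\Lambda_g)$ is upper semi-continuous in the $C^1$ topology.
\end{itemize}
\end{lem}

\begin{proof}
Identify $\Lambda_g$ with $\Lambda$ by structural stability. Entropy is upper semi-continuous by expansiveness, and the limit in \eqref{e-P} is an infimum of continuous functions of $(g,\mu)$. So the expression in braces is upper semi-continuous in $(g,\mu)$, and it is affine in $\mu$. This gives (iii) and the first part of (i). The second part of (i) is Ruelle's inequality for $f^{-1}$. Part (ii) follows from the sub-additive variational principle \cite{CFH} and \cite[Section 2]{BCH}.
\end{proof}

A \emph{horseshoe} is an infinite, totally disconnected basic set. It is conjugate to a transitive subshift of finite type. We use the following refinement of Katok's approximation theorem.

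\begin{thm}[{\cite[Theorem 3.3]{ACW}}]\label{thm-ACW}
Let $f$ be a $C^2$ diffeomorphism, $\mu$ an ergodic hyperbolic measure of positive entropy, and $\epsilon>0$. Then the $\epsilon$-neighborhood of the support of $\mu$ contains a horseshoe $\Gamma$ of entropy larger than $h_\mu(f)-\epsilon$ with the following property. There are $n_0\in\N$ and a continuous invariant splitting $T_\Gamma M=\bigoplus_\lambda E_\lambda$, indexed by the Lyapunov exponents of $\mu$, such that $\dim E_\lambda$ is the multiplicity of $\lambda$ and
$$
e^{(\lambda-\epsilon)n_0}\le\|Df^{n_0}v\|\le e^{(\lambda+\epsilon)n_0}\quad\text{for all unit vectors }v\in E_\lambda.
$$
\end{thm}

\subsection{Hyperbolic chains}

Write $v=(v^s,v^u)\in\R^p\times\R^{d-p}$ and $|v|=\max\{|v^s|,|v^u|\}$, with Euclidean norms on the factors. Given $\rho>0$, let $R=\{v:|v|\le\rho\}$.

\begin{de}
Let $0<\beta\le1/100$. A \emph{$\beta$-chain} is a sequence of $C^1$ maps $F_i:R\to\R^d$, together with linear isomorphisms $A_i=A_i^s\times A_i^u$, such that
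$$
\|A^s_i\|\le\tfrac14,\quad \|(A^u_i)^{-1}\|\le\tfrac14,\quad |F_i(0)|\le\tfrac{\rho}{8},\quad \sup_R\|DF_i-A_i\|\le\beta .
$$
An \emph{orbit} of the chain is a sequence of points $x_i\in R$ with $x_{i+1}=F_i(x_i)$.
\end{de}

Consecutive points of an orbit satisfy
\begin{equation}\label{e-half}
|x^s_{i+1}|\le\rho/2,\qquad |x^u_i|\le\rho/2.
\end{equation}
A \emph{stable graph} is the graph in $R$ of a $C^1$ map $v^s\mapsto v^u$, defined for $|v^s|\le\rho$, whose derivative has norm at most $1/2$. By the usual graph transform, the preimage under $F_i$ of a stable graph is a stable graph. Hence a finite chain has exactly one orbit with prescribed initial $s$-coordinate and final $u$-coordinate. A bi-infinite chain has exactly one orbit.

Let $(v_i)$ be the difference of two orbits. Since $R$ is convex,
\begin{equation}\label{e-sec}
|v_{i+1}-A_iv_i|\le\beta|v_i|.
\end{equation}
Therefore
\begin{equation}\label{e-hyp}
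|v^s_{i+1}|\le\tfrac12|v_i|,\qquad |v^u_i|\le\tfrac12\max\{|v_i|,|v_{i+1}|\},
\end{equation}
and consequently
\begin{equation}\label{e-max}
\max_{i\le l\le j}|v_l|=\max\{|v_i^s|,|v_j^u|\}.
\end{equation}

For a linear map $T$ in dimension at most $d$ and $a>0$, put
$$
\mathcal N(T,a)=C_0\prod_l\max\{1,\alpha_l(T)/a\}.
$$
Here $C_0=C_0(d)$ is chosen so that the closed $a$-neighborhood of the image of the unit ball under $T$ is always a union of at most $\mathcal N(T,a)$ sets of diameter at most $a$. The next lemma runs the recursive covering of \cite{Zhang, FS1} from both ends of an orbit.

\begin{lem}\label{lem-cover}
Let $K\ge1$, and let $F_{-I},\dots,F_{J-1}$ be a $\beta$-chain with $\beta\le1/(2K^2)$. Let $a_i\in[1/K,1]$. Put $\mathcal N_i=\mathcal N(A_i^s,a_i)$ for $i<0$ and $\mathcal N_i=\mathcal N((A_i^u)^{-1},a_i)$ for $i\ge0$. Let $S$ be a set of orbits, and let $\delta>0$ satisfy $\delta/K\le2\rho\prod_{i<0}a_i\le\delta$. Assume one of the following:
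\begin{itemize}
\item[(a)] $\delta/K\le2\rho\prod_{i\ge0}a_i\le\delta$;
\item[(b)] $J=0$, and differences of orbits in $S$ satisfy $|v_0^u|\le|v_0^s|+\delta$.
\end{itemize}
Then $\{x_0:(x_i)\in S\}$ is a union of at most $\prod_i\mathcal N_i$ sets of diameter at most $2\delta$.
\end{lem}

\begin{proof}
Assume (a). We subdivide $S$ repeatedly. At each stage there are indices $i\le0\le j$ such that the differences within each class satisfy
$$
|v_i^s|\le\varrho:=2\rho\prod_{-I\le l<i}a_l,\qquad |v^u_j|\le\varrho':=2\rho\prod_{j\le l<J}a_l.
$$
We start with $i=-I$, $j=J$ and a single class.

Suppose that $i<0$ and $\varrho'\le K\varrho$. Then $|v_i|\le K\varrho$ by \eqref{e-max}. By \eqref{e-sec}, the points $x^s_{i+1}$ of a class lie within $\beta K\varrho\le a_i\varrho$ of a translate of $A_i^s(B(0,\varrho))$. So we may replace $i$ by $i+1$ after cutting each class into at most $\mathcal N_i$ parts. In the same way, if $j>0$ and $\varrho\le K\varrho'$, we may replace $j$ by $j-1$ at the cost of a factor $\mathcal N_{j-1}$.

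One of these moves is available until $i=j=0$. This is clear if $i<0<j$. If $i<0=j$, then $\varrho'\le\delta\le K\varrho$, and the case $i=0<j$ is symmetric. At the end $|v_0|\le\delta$ within each class.

Assume (b), and make only moves of the first kind. For $i<0$ let $\mathfrak m=\max_{i\le l\le0}|v_l|$. Then $|v_0^u|\le\mathfrak m/2+\delta$, so \eqref{e-max} gives $\mathfrak m\le\max\{\varrho,2\delta\}\le2K\varrho$. Since $2\beta K\le a_i$, the move is again available. At the end $|v_0^s|\le\delta$ and $|v^u_0|\le2\delta$.
\end{proof}

\section{The proof of Theorem \ref{thm-1}}
\label{S-3}

We may assume that $\Lambda$ is infinite. Fix $\sigma>d^s(f,\Lambda)$ and $\sigma'>d^u(f,\Lambda)$, and let $p=\dim E^s$. Let $F=f^N$ with $N$ large. For $z\in\Lambda$ put
$$
\varphi(z)=\phi^\sigma(D_zF|E^s),\qquad a(z)=\alpha_{\min\{\lfloor\sigma\rfloor+1,\,p\}}(D_zF|E^s).
$$
Define $\varphi'(z)$ and $a'(z)$ in the same way from $D_zF^{-1}|E^u$ and $\sigma'$. By the definition of $\phi^\sigma$,
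\begin{equation}\label{e-N}
\mathcal N(D_zF|E^s,a(z))\le C_0\,\varphi(z)\,a(z)^{-\sigma},
\end{equation}
and likewise in the unstable direction.

By Lemma \ref{lem-P}(ii), we can fix $N$ so that $P(F,\log\varphi)$ and $P(F^{-1},\log\varphi')$ are less than $-\log(4C_0)$, and so that $\|DF|E^s\|$ and $\|DF^{-1}|E^u\|$ are at most $1/4$. Choose $K\ge10$ with $a,a'\ge1/K$. Choose $\rho$ so small that along every orbit in $\Lambda$ the map $F$, read in exponential charts adapted to $E^s\oplus E^u$, is a $\beta$-chain with $\beta=1/(2K^2)$. Finally choose $\rho_1>0$ so that each ball $B(z,\rho_1)$ lies in the box $R$ of the chart at $z$, and so that $\varphi$ and $\varphi'$ vary by a factor of at most $2$ on it. Below, $C$ denotes constants independent of $\delta$, $I$ and $J$.

Let $0<\delta<\rho$. For $z\in\Lambda$, let $I(z)$ and $J(z)$ be the least integers with
$$
2\rho\prod_{i=1}^{I(z)}a(F^{-i}z)\le\delta,\qquad 2\rho\prod_{j=1}^{J(z)}a'(F^{j}z)\le\delta .
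$$
Fix $I$ and $J$. Let $E_{I,J}$ be a maximal subset of $\{z:I(z)=I,\ J(z)=J\}$ that is $\rho_1$-separated for the iterates $F^{-I},\dots,F^J$. For $z\in E_{I,J}$, apply Lemma \ref{lem-cover}(a) and \eqref{e-N} to the set of $y$ with ${\rm dist}(F^iy,F^iz)\le\rho_1$ for $-I\le i\le J$. This set is covered by at most
$$
C\delta^{-\sigma-\sigma'}C_0^{I+J}w(z),\qquad w(z):=\prod_{i=1}^I\varphi(F^{-i}z)\prod_{j=1}^J\varphi'(F^jz),
$$
sets of diameter $C\delta$. As $I$, $J$ and $z$ vary, these sets cover $\Lambda$.

Take maximal $(\rho_1/3)$-separated subsets $E^-$ and $E^+$ of $\Lambda$ for the iterates $F^{-I},\dots,F^0$ and $F^0,\dots,F^J$ respectively. Assign to $z\in E_{I,J}$ a point of $E^-$ and a point of $E^+$ that $(\rho_1/3)$-shadow it on these two intervals. This assignment is injective. By the choice of $N$ and $\rho_1$,
\begin{align*}
\sum_{z\in E_{I,J}}w(z)&\le2^{I+J}\Big(\sum_{y\in E^-}\prod_{i=1}^I\varphi(F^{-i}y)\Big)\Big(\sum_{y\in E^+}\prod_{j=1}^J\varphi'(F^{j}y)\Big)\\
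&\le C(2C_0)^{-I-J}.
\end{align*}
Summing over $I$ and $J$, we cover $\Lambda$ by $C\delta^{-\sigma-\sigma'}$ sets of diameter $C\delta$. Hence $\overline{\dim}_B\Lambda\le\sigma+\sigma'$.

A stable slice is covered by finitely many arbitrarily small ones. If $\varepsilon$ is small enough, then in the chart at any $z\in\Lambda^s_\varepsilon(x)$ the differences of points of $W^s_\varepsilon(x)$ satisfy $|v^u|\le|v^s|$. We repeat the argument inside $\Lambda^s_\varepsilon(x)$, with $J=0$ and Lemma \ref{lem-cover}(b), and obtain $\overline{\dim}_B\Lambda^s_\varepsilon(x)\le\sigma$. For unstable slices we apply this to $f^{-1}$. Letting $\sigma\downarrow d^s$ and $\sigma'\downarrow d^u$ finishes the proof. \qed

\section{Return branches and a counting condition}
\label{S-4}

All our lower bounds come from the following property.

\begin{de}
A basic set $\Lambda$ of $g$ is \emph{$\sigma$-spread} if there are a Borel probability measure $\nu$ on $\Lambda$ and constants $\varepsilon_1,C>0$ such that
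$$
\nu\{y:\ W^u_{\varepsilon_1}(y)\cap B(x,\delta)\ne\emptyset\}\le C\delta^\sigma\quad\text{for all }x\in M,\ \delta>0.
$$
\end{de}

\begin{pro}\label{pro-main}
Let $f\in\mathcal H_U\cap\D$ be $C^2$, and let $0<\sigma<d^s(f,\Lambda_f)$. Then $f$ has a $C^1$-open neighborhood $\V\subset\mathcal H_U$ with the following property. Let $(g_t)\in\D_b$, and let $Q\subset[0,1]^b$ be a compact set with $g_t\in\V$ for all $t\in Q$. Then there are families $(\tilde g_t)\in\D_b$, arbitrarily close to $(g_t)$, such that $\Lambda_g$ is $\sigma$-spread whenever $g$ is sufficiently $C^1$-close to some $\tilde g_t$ with $t\in Q$.
\end{pro}

The proof occupies this section and the next. We first record how the property is used.

\begin{lem}\label{lem-spread}
Suppose that the basic set $\Lambda$ of $g$ is $\sigma$-spread.
\begin{itemize}
\item[(i)] Every stable slice has Hausdorff dimension at least $\sigma$.
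\item[(ii)] If every unstable slice has Hausdorff dimension at least $\sigma'$, then $\dim_H\Lambda\ge\sigma+\sigma'$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Take a small $\varepsilon_2\le\varepsilon_1$, and a ball $B$ centered in the support of $\nu$ that is much smaller still. For $w,y\in\Lambda\cap B$, the set $W^s_{\varepsilon_2}(w)\cap W^u_{\varepsilon_2}(y)$ is a single point $[w,y]\in\Lambda$. The image of $\nu|_B$ under $y\mapsto[w,y]$ is a non-zero measure that gives mass at most $C\delta^\sigma$ to balls of radius $\delta$. So $\dim_H\Lambda^s_{\varepsilon_2}(w)\ge\sigma$ for all $w\in\Lambda\cap B$.

Now let $x$ and $\varepsilon$ be arbitrary. By transitivity and the local product structure, some $x'\in\Lambda^s_{\varepsilon/2}(x)$ has $g^{-n}x'\in B$ for infinitely many $n>0$. For large such $n$ we have $g^n\big(\Lambda^s_{\varepsilon_2}(g^{-n}x')\big)\subset\Lambda^s_\varepsilon(x)$, which proves (i).

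(ii) By (i) we may assume that $\sigma'>0$. Let $0<\tau<\sigma'$, and suppose that $\mathcal H^{\sigma+\tau}(\Lambda)=0$. For each $n$, cover $\Lambda$ by closed balls $B_{n,i}$ of radii $\delta_{n,i}$ with $\sum_i\delta_{n,i}^{\sigma+\tau}<2^{-n}$. Then
$$
\int\sum_{n,i}\delta_{n,i}^\tau\,\mathbf 1\{W^u_{\varepsilon_1}(y)\cap B_{n,i}\ne\emptyset\}\,d\nu(y)\le C.
$$
Any $y$ at which the integrand is finite has $\mathcal H^\tau(\Lambda^u_{\varepsilon_1}(y))=0$, a contradiction.
\end{proof}

\subsection{Return branches}

Fix $f$ as in Proposition \ref{pro-main}. Write $d^s=d^s(f,\Lambda_f)$ and $p=\dim E^s$. By Lemma \ref{lem-P}(i), there is an ergodic measure $\mu$ attaining the supremum in \eqref{e-P} at $d^s$. Let $h$ be its entropy, and let $-\chi_1\ge\dots\ge-\chi_p$ be its negative exponents, counted with multiplicity. Put
\begin{gather*}
S_j=\chi_1+\dots+\chi_j,\qquad \Delta_j=\max\{0,h-S_j\},\\
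\chi=\chi_{\lceil d^s\rceil},\qquad k=\#\{i:\chi_i<\chi\},\qquad k'=\#\{i:\chi_i\le\chi\}.
\end{gather*}
The equation $P^s(d^s)=0$ reads
\begin{equation}\label{e-h}
h=S_k+(d^s-k)\chi,\qquad k<d^s\le k'.
\end{equation}
Thus $h>0$, $\Delta_k=(d^s-k)\chi$ and $\Delta_{k'}=0$.

Let $\epsilon>0$ be less than one hundredth of $h$, of $\chi_1$, and of every non-zero difference of the $\chi_i$. The constants implied by $O(\epsilon)$ will depend only on $d$, $h$ and the $\chi_i$.

\begin{lem}\label{lem-branch}
For every large $N$ and every small $\beta>0$, there exist $\rho,\rho_0>0$, a smooth chart identifying $2R$ with a subset of $U$, and a $C^1$-bounded open neighborhood $\V\subset\mathcal H_U$ of $f$ with the following property. For infinitely many $m$ there is a finite set $\A$, with $\#\A\ge e^{(h-3\epsilon)m}$, such that (i)--(iii) hold for all $g,g'\in\V$ and $a\in\A$.
\begin{itemize}
\item[(i)] To $a$ corresponds a $\beta$-chain of iterates $g^{n_i}$ read in charts, with $N\le n_i\le2N$ and $\sum_in_i=m$. The first and last charts are the given one. The charts, the $n_i$ and the $A_i$ do not depend on $g$. For each value $\lambda$ among $\chi_1,\dots,\chi_p$, the map $A_i^s$ preserves ${\rm span}\{e_l:\chi_l=\lambda\}$, and its singular values there lie in $[e^{-(\lambda+2\epsilon)n_i},e^{-(\lambda-2\epsilon)n_i}]$.
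\item[(ii)] Let $V_a^g$ and $H_a^g$ be the sets of initial and final points of the orbits of this chain. Then $g^i(V_a^g)\subset U\setminus2R$ for $0<i<m$.
\item[(iii)] For $a'\ne a$ there is $0<i<m$ such that the distance between $g^{-i}(H^g_a)$ and $(g')^{-i}(H^{g'}_{a'})$ is at least $\rho_0$.
\end{itemize}
If $\D$ preserves a form, then this form is constant in the given chart.
\end{lem}

\begin{proof}
Let $\Gamma$ be given by Theorem \ref{thm-ACW}. By local maximality we may assume that $\Gamma\subset\Lambda_f$. Give $T_\Gamma M$ a continuous inner product that makes the splitting orthogonal. If $N$ is large and $n\ge N$, then $Df^n$ satisfies the bounds in (i), as well as the bounds $1/4$ required of a chain.

A transitive subshift of finite type with positive entropy contains proper transitive subshifts of finite type with almost the same entropy. So there is a horseshoe $\Gamma'\subsetneq\Gamma$ of entropy larger than $h-2\epsilon$. Take a word that occurs in $\Gamma$ but not in $\Gamma'$, and extend it in both directions to a sequence whose two tails come from $\Gamma'$. This gives a point $z\in\Gamma\setminus\Gamma'$ asymptotic to $\Gamma'$ in both time directions. It is isolated in the compact invariant set $Y=\Gamma'\cup\{f^iz:i\in\mathbb Z\}$. Choose $\rho_0$ so that
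\begin{itemize}
\item ${\rm dist}(z,Y\setminus\{z\})>2\rho_0$, and the $\rho_0$-neighborhood of $Y$ lies in $U$;
\item for all large $n$, the set $\Gamma'$ contains an $(n,2\rho_0)$-separated set with at least $e^{(h-2\epsilon)n}$ points.
\end{itemize}

Given $\rho'>0$, every point of $\Gamma'$ can be joined to $z$, and $z$ to it, by $\rho'$-pseudo-orbits in $Y$ of bounded length that meet $z$ only at an end. Attach such pseudo-orbits to both ends of the separated orbit segments, and keep the most frequent pair of attached lengths. For infinitely many $m$, this gives a set $\A$ of at least $e^{(h-3\epsilon)m}$ pseudo-orbits of length $m$ from $z$ to $z$. They avoid $z$ in between, and any two of them are $2\rho_0$ apart at some time.

Cut $[0,m]$ into intervals of lengths $n_i\in[N,2N]$. At the interior cutting points use exponential charts, with orthonormal coordinates adapted to the splitting. At $z$ use a chart with the same kind of derivative. If a form is preserved, take this chart to be a linear image of a Darboux or volume chart.

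Choose $\rho$ small, then $\rho'$ and $\V$ much smaller. By the uniform continuity of $Df$ and of the splitting, the maps $g^{n_i}$ form $\beta$-chains as in (i). The $g$-orbits of the points of $V_a^g$ stay within $\rho_0/4$ of the pseudo-orbit $a$, and $2R\subset B(z,\rho_0)$. This gives (ii) and (iii).
\end{proof}

We fix $N$ so that moreover $e^{\epsilon N}\ge C_0$. We then fix $\beta\le e^{-4N\chi_p}/2$, small enough for Lemma \ref{lem-cone} below.

For $g\in\V$ let $G_a=g^m:V_a\to H_a$. We omit $g$ from the notation when it is clear. For a word $\omega=\omega_1\cdots\omega_l$ over $\A$, put $G_\omega=G_{\omega_1}\circ\dots\circ G_{\omega_l}$, and call $lm$ its \emph{duration}. The image $H_\omega$ of $G_\omega$ is called a \emph{strip}. We have $H_{\omega\omega'}\subset H_\omega$, and the strips of distinct words of equal length are disjoint.

There is a constant $C_1$, independent of $m$ and $\omega$, such that for $g,g'\in\V$,
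\begin{equation}\label{e-lip}
H^{g'}_\omega\text{ lies in the closed }C_1{\rm dist}_{C^0}(g,g')\text{-neighborhood of }H_\omega^g.
\end{equation}
To see this, compare the orbits for $g$ and $g'$ that have the same initial $s$-coordinate and the same final $u$-coordinate. Their difference satisfies \eqref{e-hyp} up to an error $O({\rm dist}_{C^0}(g,g'))$. So its maximum is at most twice this error.

Let $j\in\{0,k,k'\}$. Write $v^s=(v',v'')\in\R^j\times\R^{p-j}$ and $\pi_jv=v'$, and put
$$
\C_j=\{v:\ \max\{|v'|,|v^u|\}\le|v''|\}.
$$
A \emph{$j$-set} is a subset of $R$ all of whose differences lie in $\C_j$. For example, the intersection of a stable graph with a fiber of $\pi_j$ is a $j$-set.

\begin{lem}\label{lem-cone}
Let $g\in\V$, and let $\omega$ be a word of duration $\tau$.
\begin{itemize}
\item[(i)] If $D$ is a $j$-set, then so is $G_\omega^{-1}(D\cap H_\omega)$. If $j<p$, then
$$
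{\rm diam}(D\cap H_\omega)\le3\rho e^{-(\chi_{j+1}-3\epsilon)\tau}.
$$
\item[(ii)] If $j\ge1$ and $x-y\notin\C_j$, then $|G_\omega x-G_\omega y|\ge2^{-1/2}e^{-(\chi_j+3\epsilon)\tau}|x-y|$.
\item[(iii)] Let $j\ge1$, let $W$ be a stable graph, and let $|c|\le\rho/2$. Parametrize the disc $G_\omega^{-1}(W\cap H_\omega)\cap\{v''=c\}$ by $v'$. Then the map $\Psi=\pi_j\circ G_\omega$ on this disc satisfies
$$
|\Psi(v')-\Psi(w')|\ge e^{-(\chi_j+3\epsilon)\tau}|v'-w'|,\qquad |\det D\Psi|\ge e^{-(S_j+3d\epsilon)\tau}.
$$
\end{itemize}
\end{lem}

\begin{proof}
For a difference $(v_i)$ of two orbits, put $\mathfrak a_i=\max\{|v_i'|,|v_i^u|\}$ and $\mathfrak b_i=|v_i''|$. Then $|v_i|\le\sqrt2\max\{\mathfrak a_i,\mathfrak b_i\}$. If $\beta$ is small, \eqref{e-sec} and Lemma \ref{lem-branch}(i) give
\begin{align*}
\mathfrak b_{i+1}&\le e^{-(\chi_{j+1}-3\epsilon)n_i}\max\{\mathfrak a_i,\mathfrak b_i\}&&\text{if }j<p,\\
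\mathfrak a_{i+1}&\ge e^{-(\chi_j+3\epsilon)n_i}\mathfrak a_i&&\text{if }\mathfrak a_i>\mathfrak b_i.
\end{align*}
For $j=0$ the factor in the second line is to be read as $1$. Since $\chi_{j+1}-\chi_j>6\epsilon$ when $0<j<p$, the complement of $\C_j$ is forward invariant. Iterating the two inequalities proves (i) and (ii).

In (iii), the non-zero differences start outside $\C_j$ and so remain outside it. At every step the points lie on a stable graph, so $|v_i^u|\le(|v_i'|+|v_i''|)/2$. If $|v_i''|\ge|v_i'|$, this would force $v_i\in\C_j$. Hence $\mathfrak a_i=|v_i'|$ and $|v_i|\le\sqrt2|v_i'|$, which gives the first inequality.

The bound $|v_i|\le\sqrt2|v_i'|$ passes to tangent vectors. Thus $D\Psi$ is a product of matrices, each within $\sqrt2\beta$ of the corresponding $A_i^s|\R^j$. For small $\beta$ this gives the second inequality.
\end{proof}

\subsection{The counting condition}

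Let $\mathcal J=\{k,k'\}\setminus\{0,p\}$. Fix $T\in\N$ such that
\begin{equation}\label{e-T}
T(\chi_{j+1}-\chi_j-6\epsilon)\ge4\chi_p\quad\text{for }j\in\mathcal J.
\end{equation}
Let $L\in\N$, and let $m$ be large in terms of $L$. Choose disjoint sets $\A_1,\dots,\A_L\subset\A$, each with $\lceil e^{(h-4\epsilon)m}\rceil$ elements. Put
$$
\B=\A_1\times\dots\times\A_L,\qquad n=Lm,\qquad \delta_j=3\rho e^{-(\chi_{j+1}-3\epsilon)Tn}\quad(j\in\mathcal J).
$$
Then $e^{(h-4\epsilon)n}\le\#\B\le e^{hn}$. We regard the elements of $\B$ as words of duration $n$. The strips $H_\omega$ with $\omega\in\B^\ell$ are said to have \emph{depth} $\ell$.

\begin{de}
A map $g\in\V$ satisfies the \emph{counting condition} if, for every $j\in\mathcal J$, every $\theta\in\B^T$ and every $E\subset R$ of diameter at most $\delta_j$,
$$
\#\{\omega\in\B:\ H_{\theta\omega}\cap E\ne\emptyset\}\le e^{(\Delta_j+6d\epsilon)n}.
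$$
\end{de}

\begin{lem}\label{lem-crit}
If $g\in\V$ satisfies the counting condition, then $\Lambda_g$ is $(d^s-O(\epsilon))$-spread.
\end{lem}

\begin{proof}
In this proof $C$ is independent of the depths and of the ball considered. There are four steps.

{\sl Step 1}. For $j\in\{k,k'\}$, every $j$-set $D$ meets at most $Ce^{(\Delta_j+6d\epsilon)\ell n}$ strips of depth $\ell$.

For $j=0$ this holds because $\Delta_0=h$. For $j=p$ it holds because $D$ has at most one point. Let $j\in\mathcal J$, and consider a word $\gamma\theta$ with $\gamma\in\B^{\ell-T}$ and $\theta\in\B^T$. By Lemma \ref{lem-cone}(i), the set $E=G_\gamma^{-1}(D\cap H_\gamma)\cap H_\theta$ has diameter at most $\delta_j$. If $D$ meets $H_{\gamma\theta\omega}$, then $E$ meets $H_{\theta\omega}$. So from depth $T$ onwards, each strip contains at most $e^{(\Delta_j+6d\epsilon)n}$ strips of the next depth that meet $D$.

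{\sl Step 2}. We define the measure. Each sequence $(\omega^i)_{i\in\mathbb Z}\in\B^{\mathbb Z}$ defines a bi-infinite chain. Its orbit passes through a point $y$ of
$$
D_\omega=\bigcap_{\ell\ge1}H_{\omega^1\cdots\omega^\ell}.
$$
The $g$-orbit of $y$ stays in $U$, so $y\in\Lambda_g$. Let $\nu$ be the law of $y$ under the uniform Bernoulli measure. By \eqref{e-half}, the orbit of $y$ stays in the half-size boxes. Hence $W^u_{\varepsilon_1}(y)\subset D_\omega$ for some fixed $\varepsilon_1>0$.

By the graph transform, $D_\omega$ meets every set $\{v^u={\rm const}\}$ in $R$. By Lemma \ref{lem-cone}(i) with $j=0$, its differences satisfy $|v^s|\le|v^u|$.

Fix $x\in R$ and $\delta=\rho e^{-\chi\ell n}$, and let $W=R\cap\{v^u=x^u\}$. If $D_\omega$ meets $B(x,\delta)$, then it meets $W\cap B(x,2\delta)$. Call a finite word over $\B$ \emph{relevant} if it is a prefix of some $\omega^1\omega^2\cdots$ for which $D_\omega$ meets $W\cap B(x,2\delta)$. It suffices to bound the proportion of relevant words of some length.

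{\sl Step 3}. There are at most $Ce^{O(\epsilon)\ell n}$ relevant words in $\B^\ell$.

Let $\gamma\in\B^\ell$ be relevant. Then $W\cap B(x,2\delta)$ contains a point $G_\gamma(w)$ with $|w^s|\le\rho/2$. Apply Lemma \ref{lem-cone}(iii) with $j=k'$ and $c=w''$, recalling that $\chi_{k'}=\chi$. The map $\Psi$ is open, and its domain contains the ball of radius $\rho/4$ about $w'$. So $\pi_{k'}(W\cap H_\gamma)$ contains a ball of radius $\frac14\delta e^{-3\epsilon\ell n}$, which lies inside $B(\pi_{k'}x,3\delta)$.

The fibers of $\pi_{k'}$ in $W$ are $k'$-sets, and $\Delta_{k'}=0$. By Step 1, each point belongs to at most $Ce^{6d\epsilon\ell n}$ of these balls. Comparing volumes proves the claim.

{\sl Step 4}. Put $\ell'=\lceil2\chi/\chi_1\rceil\ell$ and fix $\gamma\in\B^\ell$. We claim that the number of relevant words $\gamma\gamma'\in\B^{\ell'}$ is at most
\begin{equation}\label{e-ext}
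C\delta^k\,e^{(S_k+3d\epsilon)\ell'n}\,e^{(\Delta_k+6d\epsilon)(\ell'-\ell)n}.
\end{equation}
This is trivial if $k=0$, so let $k\ge1$. By Lemma \ref{lem-cone}(i) with $j=0$, the set $W\cap H_{\gamma\gamma'}$ has diameter at most $3\delta$. So for relevant $\gamma\gamma'$ its image under $\pi_k$ lies in $B(\pi_kx,5\delta)$. By Lemma \ref{lem-cone}(iii), this image has volume at least $C^{-1}e^{-(S_k+3d\epsilon)\ell'n}$.

If $D$ is a fiber of $\pi_k$ in $W$, then $G_\gamma^{-1}(D\cap H_\gamma)$ is a $k$-set. By Step 1, each point therefore belongs to at most $Ce^{(\Delta_k+6d\epsilon)(\ell'-\ell)n}$ of the images. Comparing volumes gives \eqref{e-ext}.

Finally, $\#\B^{\ell'}\ge e^{(h-4\epsilon)\ell'n}$ and $S_k+\Delta_k=h$. By Step 3, \eqref{e-ext} and \eqref{e-h}, the proportion of relevant words in $\B^{\ell'}$ is at most
$$
C\delta^ke^{-\Delta_k\ell n+O(\epsilon)\ell n}\le C\delta^{d^s-O(\epsilon)}.
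$$
Every small radius is comparable to one of the radii $\delta$ considered, so the lemma follows.
\end{proof}

\section{Transversality for translations of the branches}
\label{S-5}

We keep the notation of Section \ref{S-4}, with $\epsilon$ so small that the exponent in Lemma \ref{lem-crit} exceeds $\sigma$. Let $(g_t)$ and $Q$ be as in Proposition \ref{pro-main}. Fix a finite order $1\le r_0\le r$ in which the perturbation is required to be small.

\subsection{The perturbations}

The maps $(t,x)\mapsto g_t^{-i}(x)$, $i\le m$, are Lipschitz with constants at most exponential in $m$. By Lemma \ref{lem-branch}(iii), there is thus $C_2\ge1$ such that for large $m$ the sets
$$
Z_a=\{(t,x):\ t\in Q,\ x\in H_a^{g_t}\},\qquad a\in\A,
$$
are at mutual distance at least $e^{-C_2m}$. Choose smooth functions $\zeta_a$ on $\R^b\times\R^d$ such that $\zeta_a=1$ within distance $e^{-C_2m}/8$ of $Z_a$, and $\zeta_a=0$ beyond distance $e^{-C_2m}/3$. We can arrange that their derivatives of order $i$ are $O_i(e^{iC_2m})$.

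Put $\eta=e^{-(r_0+2)C_2m}$. Let $\xi=(\xi_a)_{a\in\A}$ be independent random vectors, each uniformly distributed in $[-\eta,\eta]^p\times\{0\}$. Define a vector field $X_t$, supported in the interior of $2R$, as follows.
\begin{itemize}
\item If no form is preserved, let $X_t=\sum_a\zeta_a(t,\cdot)\xi_a$.
\item If a form $\Omega$ is preserved, let $\vartheta_a$ be the standard primitive, with linear coefficients, of the constant form $\iota_{\xi_a}\Omega$. Define $X_t$ by $\iota_{X_t}\Omega=\sum_ad(\zeta_a(t,\cdot)\vartheta_a)$.
\end{itemize}
Let $\Phi_t$ be the time-one map of $X_t$, and put $g_t^\xi=\Phi_t\circ g_t$. The $C^{r_0}$ norm of $(t,x)\mapsto X_t(x)$ is $O(e^{-C_2m})$. So $(g^\xi_t)\in\D_b$, and this family tends to $(g_t)$ in $C^{r_0}$ as $m\to\infty$, uniformly in $\xi$. In particular $g^\xi_t\in\V$ for $t\in Q$ and large $m$.

Fix $t\in Q$, and mark the objects associated with $g_t^\xi$ by a superscript $\xi$. The map $\Phi_t$ is the translation by $\xi_a$ on $H_a$. By Lemma \ref{lem-branch}(ii) and \eqref{e-half}, we have $V_a\subset V_a^\xi$ and $G_a^\xi=G_a+\xi_a$ on $V_a$. The preimages of $\{v^u={\rm const}\}$ under $G_a$ and under $G^\xi_a$ are both stable graphs. The first is contained in the second, so they coincide. Hence
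\begin{equation}\label{e-transl}
V_a^\xi=V_a,\qquad G_a^\xi=G_a+\xi_a.
\end{equation}
In particular, $H^\xi_\omega$ depends only on those $\xi_a$ for which $a$ occurs in $\omega$.

The following estimate is our form of the GTC. Up to a factor $e^{O(\epsilon)\tau}$, the quantity $e^{-S_j\tau}$ in it is the singular value function $\phi^j$ of the stable derivative along the tail $\omega_i\cdots\omega_L$.

\begin{lem}\label{lem-gtc}
There is $C_3\ge1$, depending only on $d$ and $\rho$, such that the following holds for large $m$. Let $t\in Q$, $j\in\mathcal J$ and $\theta\in\B^T$, and let $B$ be a ball of radius $4\delta_j$. Let $\omega=\omega_1\cdots\omega_L\in\B$, and suppose that the letter $\omega_i$ does not occur in $\theta$. Then, with $\tau=(L-i+1)m$,
$$
\mathbb P\big(H^\xi_{\theta\omega}\cap B\ne\emptyset\ \big|\ \xi_a,\ a\ne\omega_i\big)\le C_3\eta^{-d}e^{-(S_j-3d\epsilon)\tau}.
$$
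\end{lem}

We postpone the proof and first deduce the proposition.

\subsection{Proof of Proposition \ref{pro-main}, assuming Lemma \ref{lem-gtc}}

Choose $L\ge d(r_0+2)C_2/\epsilon$, so that $\eta^{-d}\le e^{\epsilon n}$. Fix $t$, $j$, $\theta$ and $B$ as in Lemma \ref{lem-gtc}. Let $\mathcal E_\omega$ be the event that $H^\xi_{\theta\omega}$ meets $B$, and let $Y=\sum_{\omega\in\B}\mathbf 1_{\mathcal E_\omega}$. For $q\in\N$,
$$
\mathbb E\,Y^q=\sum_{\omega^1,\dots,\omega^q\in\B}\mathbb P(\mathcal E_{\omega^1}\cap\dots\cap\mathcal E_{\omega^q}).
$$
For $1\le l\le q$, let $i_l$ be the first position at which the letter of $\omega^l$ occurs neither in $\theta$ nor in $\omega^1,\dots,\omega^{l-1}$. Put $i_l=L+1$ if there is no such position. The events $\mathcal E_{\omega^1},\dots,\mathcal E_{\omega^{l-1}}$ do not depend on the translation attached to that letter. So Lemma \ref{lem-gtc}, applied for $l=q,q-1,\dots,1$, gives
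$$
\mathbb P(\mathcal E_{\omega^1}\cap\dots\cap\mathcal E_{\omega^q})\le\prod_{l=1}^qC_3\eta^{-d}e^{-(S_j-3d\epsilon)(L-i_l+1)m}.
$$
The factors with $i_l=L+1$ are at least $1$, so they need no estimate.

Given $\omega^1,\dots,\omega^{l-1}$, at most $q+T$ letters of each $\A_i$ have been used. So at most $(q+T)^Le^{h(L-i+1)m}$ words $\omega^l$ have $i_l=i$. Summing over $\omega^q,\dots,\omega^1$ in turn, we get
$$
\mathbb E\,Y^q\le\Big((L+1)(q+T)^LC_3\,\eta^{-d}e^{(\Delta_j+3d\epsilon)n}\Big)^q\le e^{q(\Delta_j+(3d+2)\epsilon)n}
$$
when $m$ is large in terms of $L$ and $q$. By Markov's inequality,
\begin{equation}\label{e-tail}
\mathbb P\big(Y>e^{(\Delta_j+6d\epsilon)n}\big)\le e^{-q\epsilon n}.
\end{equation}

For each $j\in\mathcal J$, choose a $\delta_j$-net of $R$. The families $(g^\xi_t)$ are Lipschitz in $t$, uniformly in $\xi$ and $m$. So we can also choose a set of $O(\delta_j^{-b})$ parameters in $Q$, independent of $\xi$, such that each $t\in Q$ has a $t'$ in this set with $C_1{\rm dist}_{C^0}(g^\xi_t,g^\xi_{t'})\le\delta_j$.

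Consider all choices of $j$, of $t'$ in this set, of $\theta\in\B^T$, and of a ball $B$ of radius $4\delta_j$ centered in the net. There are at most $e^{C_4n}$ of them, with $C_4$ independent of $q$ and $m$. Fix $q>C_4/\epsilon$, and then take $m$ large. By \eqref{e-tail}, there is $\xi$ for which $Y\le e^{(\Delta_j+6d\epsilon)n}$ in all these cases. Put $\tilde g_t=g_t^\xi$.

Let $t\in Q$, and let $g\in\V$ satisfy $C_1{\rm dist}_{C^0}(g,\tilde g_t)\le\delta_j$ for all $j\in\mathcal J$. A set $E\subset R$ of diameter at most $\delta_j$ lies within $2\delta_j$ of a point $c$ of the net. If $H^g_{\theta\omega}$ meets $E$, then by \eqref{e-lip} the corresponding strip of $\tilde g_{t'}$ meets $B(c,4\delta_j)$. Hence $g$ satisfies the counting condition, and $\Lambda_g$ is $\sigma$-spread by Lemma \ref{lem-crit}. \qed

\subsection{Proof of Lemma \ref{lem-gtc}}

Fix all $\xi_a$ with $a\ne\omega_i$. Write $\xi_{\omega_i}=(\xi',\xi'',0)$ with $\xi'\in\R^j$, and fix $\xi''$ as well. Put
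$$
\gamma=\theta\omega_1\cdots\omega_{i-1},\qquad \gamma'=\omega_i\cdots\omega_L.
$$
The sets $\A_1,\dots,\A_L$ are disjoint, so the letter $\omega_i$ occurs exactly once in $\theta\omega$. By \eqref{e-transl}, the set
$$
X=(G^\xi_\gamma)^{-1}(B\cap H_\gamma^\xi)
$$
does not depend on $\xi_{\omega_i}$. Also $H^\xi_{\gamma'}=H+\xi_{\omega_i}$, where $H$ is the strip of $\gamma'$ obtained by setting $\xi_{\omega_i}=0$. So we have to estimate the Lebesgue measure of
$$
\Xi=\{\xi'\in\R^j:\ X\cap(H+(\xi',\xi'',0))\ne\emptyset\}.
$$

Put $\delta=2\rho e^{-\chi_j\tau}$. Let $w$ be a difference of two points of $X$, and suppose that $w\notin\C_j$. The duration of $\gamma$ is at most $(T+1)n$. By Lemma \ref{lem-cone}(ii) and \eqref{e-T},
$$
|w|\le8\sqrt2\,\delta_j\,e^{(\chi_j+3\epsilon)(T+1)n}\le34\rho e^{-2\chi_pn}\le\delta
$$
for large $m$. Hence every difference $w$ of points of $X$ satisfies
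\begin{equation}\label{e-X}
\max\{|w'|,|w^u|\}\le|w''|+\delta.
\end{equation}

For each $\xi'\in\Xi$, choose $x(\xi')\in H$ with $x(\xi')+(\xi',\xi'',0)\in X$. Let $v=x(\xi'_1)-x(\xi_2')$. Applying \eqref{e-X} to $w=v+(\xi_1'-\xi_2',0,0)$, we find
\begin{equation}\label{e-two}
|v^u|\le|v^s|+\delta,\qquad |\xi_1'-\xi_2'|\le2|v|+\delta.
\end{equation}

By the first inequality, Lemma \ref{lem-cover}(b) applies to the chain of $\gamma'$ and the orbits ending at the points $x(\xi')$. We take $a_l=e^{-\chi_jn_l}$ and $K=e^{2N\chi_p}$. By Lemma \ref{lem-branch}(i) and the inequality $C_0\le e^{\epsilon N}$,
$$
\mathcal N(A_l^s,a_l)\le e^{(j\chi_j-S_j+3d\epsilon)n_l}.
$$
So the points $x(\xi')$ fall into at most $e^{(j\chi_j-S_j+3d\epsilon)\tau}$ sets of diameter at most $2\delta$. By the second inequality in \eqref{e-two}, $\Xi$ is a union of the same number of sets of diameter at most $5\delta$. Its measure is therefore at most
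$$
(10\delta)^je^{(j\chi_j-S_j+3d\epsilon)\tau}=(20\rho)^je^{-(S_j-3d\epsilon)\tau}.
$$
The density of $\xi'$ is at most $\eta^{-d}$. Integrating over $\xi''$ proves the lemma. \qed

\section{The proof of Theorem \ref{thm-2} and final questions}
\label{S-6}

\begin{proof}[Proof of Theorem \ref{thm-2}]
Let $U\subset M$ be open and let $l\in\N$. Let $\mathcal O(U,l)$ be the set of $f\in\mathcal H_U$ for which there is $\sigma\ge0$ such that, for all $g$ in a $C^1$-neighborhood of $f$,
$$
\Lambda_g\text{ is }\sigma\text{-spread}\quad\text{and}\quad d^s(g,\Lambda_g)<\sigma+1/l.
$$
This set is $C^1$-open. For a closed cube $Q\subset[0,1]^b$, consider the open subsets of $\D_b$
\begin{align*}
\mathcal F(U,Q)&=\{(f_t):\ f_t\in\mathcal H_U\text{ for all }t\in Q\},\\
\mathcal G(U,Q,l)&=\{(f_t):\ f_t\in\mathcal O(U,l)\text{ for all }t\in Q\}.
\end{align*}

We claim that $\mathcal G(U,Q,l)$ is dense in $\mathcal F(U,Q)$. Let $(f_t)\in\mathcal F(U,Q)$. If $r=1$, we first approximate it by a smooth family, so we may assume that each $f_t$ is $C^2$. If the basic sets are periodic orbits, we can take $\sigma=0$ and there is nothing to prove.

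Otherwise, for each $t_0\in Q$ choose $\sigma>0$ with $\sigma<d^s(f_{t_0},\Lambda_{f_{t_0}})<\sigma+1/l$. Let $\V$ be the neighborhood of $f_{t_0}$ given by Proposition \ref{pro-main}. By Lemma \ref{lem-P}(iii), we can shrink $\V$ so that $d^s<\sigma+1/l$ on it. Cover $Q$ by finitely many compact sets $Q_i$, each of which is mapped by $t\mapsto f_t$ into one such neighborhood $\V_i$.

Apply Proposition \ref{pro-main} to $Q_1,Q_2,\dots$ in turn. Make each perturbation so small that the inclusions in the $\V_i$, and the open conditions already obtained, are preserved. The resulting family lies in $\mathcal G(U,Q,l)$. This proves the claim.

It follows that $\mathcal G(U,Q,l)\cup\big(\D_b\setminus\overline{\mathcal F(U,Q)}\big)$ is open and dense. Let $\mathcal R$ be the intersection of these sets over all $l$, all cubes $Q$ with rational vertices, and all finite unions $U$ of sets from a countable base of $M$. Inversion is a homeomorphism of $\D_b$. So the families $(f_t)$ for which both $(f_t)$ and $(f_t^{-1})$ belong to $\mathcal R$ form a residual set.

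Take such a family, a parameter $t$, and a basic set $\Lambda$ of $f_t$. There are $U$ and $Q\ni t$ as above such that $\Lambda=\Lambda_{f_t}$ and the family lies in $\mathcal F(U,Q)$. Hence both $f_t$ and $f_t^{-1}$ belong to $\mathcal O(U,l)$ for every $l$.

Write $d^s=d^s(f_t,\Lambda)$ and $d^u=d^u(f_t,\Lambda)$. Apply Lemma \ref{lem-spread} to $g$ and to $g^{-1}$, for $g$ sufficiently $C^1$-close to $f_t$. It shows that all stable slices of $\Lambda_g$ have Hausdorff dimension at least $d^s-1/l$, that all unstable slices have Hausdorff dimension at least $d^u-1/l$, and that
$$
\dim_H\Lambda_g\ge d^s+d^u-2/l.
$$
Taking $g=f_t$, letting $l\to\infty$ and using Theorem \ref{thm-1}, we obtain (i) and (ii). The same inequality shows that $g\mapsto\dim_H\Lambda_g$ is lower semi-continuous at $f_t$. Upper semi-continuity at $f_t$ follows from Theorem \ref{thm-1}, Lemma \ref{lem-P}(iii) and (ii). This proves (iii).
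\end{proof}

We close with two problems that our method does not decide.

\medskip
\noindent{\bf Question 1}. Does the sum rule also hold for the exceptional maps? More precisely, does every basic set of a $C^2$ diffeomorphism satisfy
$$
\dim_H\Lambda=\sup_{x\in\Lambda}\dim_H\Lambda^s_\varepsilon(x)+\sup_{x\in\Lambda}\dim_H\Lambda^u_\varepsilon(x)?
$$

\medskip
\noindent{\bf Question 2}. Our perturbations have small support in phase space. Does Theorem \ref{thm-2} have an analogue in classes where such perturbations are not available, for instance for real-analytic diffeomorphisms or for open billiards in $\R^3$?

\end{document}
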